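\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}

\def\de{\mathrm d}
\def\e{\varepsilon}
\def\al{\alpha}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\G{\mathcal{G}}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\R{\mathbb{R}}
\def\RR{\mathcal{R}}
\def\S{\mathcal{S}}
\def\im{\mathop{\mathsf{Im}}\nolimits}
\def\re{\mathop{\mathsf{Re}}\nolimits}
\def\amax{a_{\max}}
\def\amin{a_{\min}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{A weakly conjugate operator at the multi-cluster thresholds
of $N$-body Coulomb systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a limiting absorption principle that is uniform down to a threshold of an
$N$-body Schr\"odinger operator. The threshold may be embedded and may involve any
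number of fragments, charged or neutral. The pair potentials have Coulomb tails of
arbitrary signs. If no proper subsystem has a threshold state and the dipoles of the
neutral fragments are subcritical, the estimate holds exactly when the whole system
has no threshold state. Such states are absent for generic short-range forces. At the
complete break-up threshold of a pure Coulomb system no assumption is needed, and the
estimate holds on $[0,\infty)$ with an absolute constant.
\end{abstract}

\noindent
{\bf Mathematics Subject Classification (2020):} 35P05, 47A10, 81Q10, 81U10.

\noindent
{\bf Key words:} weakly conjugate operator, limiting absorption principle,
multi-cluster threshold, $N$-body Coulomb system.

\section{Introduction}

Away from thresholds and eigenvalues, the resolvent of an $N$-body Schr\"odinger
operator $H$ has been under control since \cite{M} and \cite{PSS}. For two particles
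the threshold is also well understood, both for rapidly decaying potentials \cite{JK}
and for slowly decaying attractive ones (see \cite{FS}, \cite{IT} and their references).
Much less is known for $N\geq3$. Zero energy can be reached when the interactions are
small \cite{IO} or repulsive \cite{L}. Wang \cite{W} treated a special case of the
lowest threshold, and Skibsted and Wang \cite{SW} have studied systematically the
thresholds at which the system splits into {\it two} fragments, Coulomb systems
included. Their work is the closest to ours. It rests on a reduction to an effective
one-body problem.

With three or more fragments the effective problem is again a many-body problem. Some
of its forces attract, some repel, those acting on neutral fragments are of short
range, and its own thresholds may accumulate at the energy under study. To our
knowledge no resolvent estimate has been published in this situation. We prove here that
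\begin{equation}\label{goal}
\sup\big\{\|\jp x^{-1}(H-z)^{-1}\jp x^{-1}\|\ :\
\tau\leq\re z\leq\tau+\kappa_0,\ \im z\neq0\big\}\ <\ \infty
\end{equation}
for some $\kappa_0>0$, at a threshold $\tau$ with any number of fragments. Two things
are assumed: the absence of eigenfunctions and resonance states at $\tau$, and a Hardy
inequality for the dipoles of the neutral fragments.

The method of the weakly conjugate operator \cite{BKM,BM} derives uniform resolvent
bounds from a commutator $[iH,A]$ that is merely positive and injective. Richard
\cite{R} showed that positivity of $[iH,A]-cH$ with some $c>0$ is enough for a bound on
$[0,\infty)$; see \cite{BG} and \cite{BoM} for later versions of the method. Our
starting point is the virial identity for Coulomb forces. If $D$ generates the
dilations, then $[iH,D]-H$ is the kinetic energy $T$, whatever the charges are.
Three obstacles remain.

First, \cite{R} requires $[iH,A]$ to be dominated by the positive operator, and a
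Coulomb potential is not dominated by $T$. We remove this requirement by rotating the
spectral parameter in Mourre's differential inequality.

Second, at a negative threshold one finds $[iH,D]-(H-\tau)=T+\tau$, which has no sign.
We correct $D$ so that it dilates the positions of the fragments without deforming
them, and we ask for positivity only on the energy shell. It is measured in a norm that
sees only the kinetic energy of the fragments in the threshold channels.

Third, the errors in the commutator extend along the collision planes and are not
compact. We treat them by induction over the subsystems, as Froese and Herbst did for
the usual Mourre estimate \cite{FH1}. The partition of unity is of Graf's type
\cite{G}, with logarithmic transitions as in the theory of virtual levels
\cite{VZ,BBV}. The use of homogeneous Sobolev spaces also comes from that theory, and
sums of overlapping channel spaces already appear in \cite{SW}.

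Section \ref{secabs} contains the abstract statement and Section \ref{secapp} the
results on Schr\"odinger operators. The commutator estimate, which is the core of the
paper, is established in Section \ref{seccom}. The theorems are deduced in Section
\ref{secproof}.

Some comments on the scope are in order. No analyticity, smallness or sign condition is
imposed on the potentials. On the other hand, we do not treat resonant subsystems, which
may produce the Efimov effect, nor supercritical dipoles, like that of an excited
hydrogen atom facing a charge. Unlike \cite{SW}, we give no description of the
singularity of the resolvent when \eqref{goal} fails.

\section{The abstract construction}\label{secabs}

Let $H$ be a self-adjoint operator in a Hilbert space with norm $\|\cdot\|$, let $\G^1$
be its form domain and $\G^{-1}$ the adjoint space. Let $A$ be a self-adjoint operator
whose unitary group leaves $\G^1$ invariant. This group induces $C_0$-groups in
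$\G^{\pm1}$, and $D(A,\G^{-1})$ denotes the domain of the generator in $\G^{-1}$. We
assume that $H\in C^2(A;\G^1,\G^{-1})$ in the sense of \cite{ABG}, fix $\tau\in\R$ and set
\begin{equation*}
S:=[iH,A]-(H-\tau)\ .
\end{equation*}

Suppose given norms $\|\cdot\|_t$ on $\G^1$ that are non-decreasing in $t\geq0$, are
equivalent to the norm of $\G^1$ for each $t>0$, and satisfy
\begin{equation}\label{bounds}
t\|u\|^2\leq c_0\|u\|_t^2\ ,\qquad
|\jp{u,Su'}|+|\jp{u,[iS,A]u'}|\leq c_0\|u\|_0\|u'\|_0\ .
\end{equation}
The dual norm on $\G^{-1}$ is written $\|\cdot\|_{t,*}$; it may be infinite if $t=0$.
Let $\E$ be the space of those $f\in D(A,\G^{-1})$ for which
$\|f\|_\E:=\|f\|_{0,*}+\|Af\|_{0,*}$ is finite.

\begin{Definition}
$A$ is weakly conjugate to $H$ at $\tau$ if there exist $\delta>0$, $c_1\geq0$ and
$\kappa_0\in(0,\infty]$ such that
\begin{equation}\label{M}
\jp{u,(S+t)u}+c_1\|(H+s-\tau-\kappa)u\|_{t,*}^2\ \geq\ \delta\|u\|_t^2\ ,
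\qquad t:=\kappa+s\ ,
\end{equation}
for all $u\in\G^1$ and all real $\kappa,s$ with $0<\kappa\leq\kappa_0$ and $s\geq0$.
\end{Definition}

Here $\kappa$ is the height above the threshold, and $s$ will be the kinetic energy of
distant spectators. If $S>0$ and $\|u\|_t^2=\jp{u,(S+t)u}$, then \eqref{M} holds with
$c_1=0$. This is the positivity used in \cite{R}.

\begin{Theorem}\label{thmabs}
If $A$ is weakly conjugate to $H$ at $\tau$, then
\begin{equation*}
|\jp{f,(H-\lambda\mp i\mu)^{-1}f}|\ \leq\ c\,\|f\|_\E^2
\end{equation*}
for all $f\in\E$, $\lambda\geq\tau$ and $\mu>0$ with $\lambda-\tau+\mu\leq\kappa_0$.
The constant $c$ depends only on $c_0$, $c_1$ and $\delta$.
\end{Theorem}

\section{Application to $N$-body Schr\"odinger operators}\label{secapp}

Consider $N\geq2$ particles in $\R^3$ with masses $m_i$. The configuration space
$X:=\{x\in\R^{3N}:\sum m_ix_i=0\}$ carries the norm $|x|^2=\sum2m_i|x_i|^2$, so that
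the kinetic energy is $T=-\Delta$. We write $\H^j$ for the Sobolev spaces and
$\jp x:=(1+|x|^2)^{1/2}$. For a pair $\al=(ij)$ let $y_\al(x):=x_i-x_j$. We study
\begin{equation*}
H:=T+\sum_\al V_\al(y_\al)\ ,\qquad V_\al(y)=\frac{q_\al}{|y|}+V^{\rm s}_\al(y)\ ,
\end{equation*}
where the $q_\al$ are arbitrary real numbers. The functions $V^{\rm s}_\al$ are real and
smooth outside the origin, and for some $\rho\in(0,1]$ and all $k\geq0$
\begin{equation}\label{short}
|(y\cdot\nabla)^kV^{\rm s}_\al(y)|\ \leq\ C_k\,|y|^{-1}\jp y^{-1-\rho}\ .
\end{equation}
The operator $H$ is self-adjoint on $\H^2(X)$, and $\G^1=\H^1(X)$.

The letters $a,b,d$ denote cluster decompositions, and $a\leq b$ means that $a$ is
finer than $b$. The extreme ones are $\amin$ and $\amax$. We write $\al\leq a$ if the
pair $\al$ lies in one cluster of $a$. As usual
$X_a:=\{x:y_\al(x)=0\hbox{ for all }\al\leq a\}$, $X^a:=X_a^\perp$, $x=x^a+x_a$ and
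$T=T^a+T_a$. The subsystem operator $H^a:=T^a+\sum_{\al\leq a}V_\al$ acts in
$L^2(X^a)$, with $H^{\amin}=0$ in $\mathbb C$. The thresholds are the eigenvalues of
the $H^a$ with $a\neq\amax$. We shall constantly use Hardy's inequality
\begin{equation}\label{hardy}
\big\||y_\al|^{-1}w\big\|_{L^2(X_a)}\leq c\,\|\nabla w\|_{L^2(X_a)}\qquad(\al\not\leq a)\ .
\end{equation}

Fix a threshold $\tau$. Let $\C$ be the set of minimal elements among the $a$ for which
$\tau$ is an eigenvalue of $H^a$. We call $a\in\C$ a {\it channel} and its clusters
{\it fragments}. Distinct channels are incomparable, and $\C=\{\amin\}$ if $\tau=0$. If
$a\in\C$, then $\tau$ is not a threshold of $H^a$. For potentials like ours, a
non-threshold eigenvalue has finite multiplicity, and its eigenfunctions $\varphi$
satisfy $e^{\theta|x^a|}\varphi\in L^2$ for some $\theta>0$ \cite{PSS,FH1,FH2}. Choose an
orthonormal basis $\varphi_{a,1},\dots,\varphi_{a,\nu_a}$ of $\ker(H^a-\tau)$ and set
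\begin{equation*}
J_aw:=\sum_l\varphi_{a,l}\otimes w_l\quad\hbox{for }w\in L^2(X_a;\mathbb C^{\nu_a})\ ,
\qquad\Pi_a:=J_aJ_a^*\ .
\end{equation*}

Let $\dot\H^1$ be the completion of $C_c^\infty$ for the norm $\|\nabla w\|$. On
\begin{equation*}
\K:=\H^1(X)\oplus\bigoplus_{a\in\C}\dot\H^1(X_a;\mathbb C^{\nu_a})
\qquad\hbox{we define}\qquad J\big(v,(w_a)\big):=v+\sum_{a\in\C}J_aw_a\ ,
\end{equation*}
and we give $\S:=J\K\subset\H^1_{\rm loc}(X)$ the quotient norm. The same construction
on $X^d$, with the channels $a<d$, yields a space $\S^d$. It equals $\H^1(X^d)$ if there
is no such channel.

\begin{Definition}
Let $d>a$ for some $a\in\C$. A $\tau$-state of $H^d$ is a non-zero $u\in\S^d$ such that
$(H^d-\tau)u=0$ in the sense of distributions.
\end{Definition}

For $N=2$ this is the familiar notion of a zero energy eigenfunction or resonance in
$\dot\H^1$.

Next, let $B,B'$ be two fragments of a channel $a$, and let $y_{BB'}(x_a)$ be the
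position of the centre of mass of $B$ relative to that of $B'$. Their interaction has
the monopole coefficient $Q_{BB'}:=\sum_{i\in B,j\in B'}q_{ij}$ and the matrix-valued
dipole term
\begin{equation*}
(M_{BB'})_{kl}:=-\frac{y_{BB'}}{|y_{BB'}|^3}\cdot\sum_{i\in B,\,j\in B'}q_{ij}\,
\big\langle\varphi_{a,k},\,y_{ij}(x^a)\,\varphi_{a,l}\big\rangle\ .
\end{equation*}
The channel is called {\it subcritical} if, for some $\delta_0\in(0,1]$,
\begin{equation}\label{sub}
T_a+\sum_{\{B,B'\}:\ Q_{BB'}=0}M_{BB'}\ \geq\ \delta_0T_a\ .
\end{equation}
Pairs with $Q_{BB'}\neq0$ do not enter this condition. In the physical case
$q_{ij}=z_iz_j$ it therefore holds if no fragment is neutral. It also holds if all
fragments are neutral, or if the dipole moments of the neutral ones have vanishing
matrix elements, for instance by parity. For two fragments with $Q_{BB'}=0$ it is the
condition called ``above the Hardy limit'' in \cite{SW}.

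\begin{Theorem}\label{thmmain}
Let $\tau$ be a threshold whose channels are subcritical, and assume that no $H^d$ with
$d\neq\amax$ has a $\tau$-state. Then the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $H$ has no $\tau$-state,
\item[{\rm (ii)}] the estimate \eqref{goal} holds for some $\kappa_0>0$.
\end{itemize}
In that case $\jp x^{-1}(H-z)^{-1}\jp x^{-1}$ has weak limits as $z\to\tau$ with
$\re z\geq\tau$ and $\pm\im z>0$. Moreover $\jp x^{-1}$ is $H$-smooth on
$[\tau,\tau+\kappa_0]$, and $H$ is purely absolutely continuous on this interval.
\end{Theorem}

The exponent of the weight cannot be lowered, even for $H=T$. The restriction
$\re z\geq\tau$ cannot be dropped, as the hydrogen atom shows. A typical example is the
hydrogen molecule, with $\tau$ the ground state energy of one atom. There are four
channels, each made of an atom, a proton and an electron, and they are subcritical by
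parity. This threshold is embedded, and infinitely many others accumulate at it.

We do not know how to exclude $\tau$-states for a given molecule. However, they are
exceptional.

\begin{Theorem}\label{thmgen}
Let $\tau$ be a threshold of $H$ with a subcritical channel $a$, and set
$W:=\sum_{\al\not\leq a}e^{-|y_\al|^2}$. For all $g\in\R$ outside a countable set,
$H+gW$ satisfies the hypotheses of Theorem \ref{thmmain} at its threshold $\tau$, as
well as {\rm (i)} and {\rm (ii)}.
\end{Theorem}

At the highest threshold of a pure Coulomb system nothing has to be assumed.

\begin{Theorem}\label{thmcoul}
Let $V^{\rm s}_\al=0$ for all $\al$. There is an absolute constant $c$, independent of
$N$, of the masses and of the $q_\al$, such that
$\big\||x|^{-1}(H-z)^{-1}|x|^{-1}\big\|\leq c$ whenever $\re z\geq0$ and $\im z\neq0$.
\end{Theorem}

Let us describe the conjugate operator behind Theorem \ref{thmmain}. The generator of
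dilations $D:=-i(x\cdot\nabla+\frac12\dim X)$ splits as $D=D^a+D_a$. We set
\begin{equation*}
A:=D-\sum_{a\in\C}\Theta_a\ ,\qquad\Theta_a:=D^a\Pi_a+\Pi_aD^a-\Pi_aD^a\Pi_a\ .
\end{equation*}
The operator $\Theta_a$ is of finite rank in the variable $x^a$, and it is chosen so that
\begin{equation}\label{inter}
(D-\Theta_a)J_a=J_aD_a\ .
\end{equation}
For $t\geq0$, $U=(v,(w_a))\in\K$ and $u\in\S$ let
\begin{gather*}
\|w_a\|_t^2:=\|\nabla w_a\|^2+t\|w_a\|^2\ ,\qquad
\|U\|_t^2:=\|v\|_{\H^1}^2+t\|v\|^2+\sum_a\|w_a\|_t^2\ ,\\
\|u\|_t:=\inf\{\|U\|_t:JU=u\}\ .
\end{gather*}
Thus $\|\cdot\|_0$ is the norm of $\S$, and the dual norm is
\begin{equation}\label{dual}
\|f\|_{t,*}^2=\|(T+1+t)^{-1/2}f\|^2+\sum_{a\in\C}\|(T_a+t)^{-1/2}J_a^*f\|^2\ .
\end{equation}

\begin{Proposition}\label{prop}
These objects satisfy the standing assumptions of Section \ref{secabs}. If the channels
are subcritical and no $H^d$, $d\leq\amax$, has a $\tau$-state, then $A$ is weakly
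conjugate to $H$ at $\tau$.
\end{Proposition}

\section{Proof of the commutator estimate}\label{seccom}

The letter $c$ denotes constants that are independent of $t$ and of all localization
parameters. The three lemmas below are stated for $H$. They hold with the same proofs
for each $H^d$, if one keeps only the pairs $\al\leq d$ and the channels $a<d$.

For $a\in\C$ let $\D^a$ be the set of all $\psi$ with
$\jp{x^a}^j(D^a)^k\psi\in\H^2(X^a)$ for all $j,k\geq0$. The $\varphi_{a,l}$ belong to
$\D^a$. For $k=0$ this is elliptic regularity. The general case follows inductively by
commuting $D^a$ through the eigenvalue equation, because the iterated commutators of
$H^a$ with $D^a$ are differential operators bounded from $\H^2$ to $L^2$.

Set $J_a[\psi]w:=\psi\otimes w$ for $\psi\in\D^a$. By a {\it chain} we mean a product of
factors $J_a[\psi]$ and $J_a[\psi]^*$ with $a\in\C$, and of at most one factor $T$ or
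$(x\cdot\nabla)^kV_\al$. The channels that occur are its {\it labels}. For a family of
real numbers $n=(n_\al)$, let $\H^j_n$ be the space with norm
$\|\prod_\al\jp{y_\al}^{n_\al}u\|_{\H^j}$, on $X$ or on $X_a$. We write $1_\al$ for the
family with entry $1$ at $\al$ and $0$ elsewhere.

Let $0<\eta\leq1$. A function $\chi=F\big((|y_\al|)_\al\big)$ is called $\eta${\it-slow}
if $F$ is real and smooth, $|F|\leq1$ and $|\partial_\al F(r)|\leq\eta\jp{r_\al}^{-1}$.
It acts on functions on $X_a$ through its restriction, and hence on $\K$. The gradient
of the restriction is bounded by $c\eta\sum_{\al\not\leq a}\jp{y_\al}^{-1}$. So
\eqref{hardy} gives $\|\chi U\|_t\leq c\|U\|_t$, and shows that the form $[\chi,T_a]$ is
$O(\eta)$ on $\dot\H^1(X_a)$. We record three properties of chains.

\begin{itemize}
\item[(C1)] For $j\in\{-1,0,1\}$, the operators $J_a[\psi]$ and $J_a[\psi]^*$ are
bounded between $\H^j_n(X_a)$ and $\H^j_n(X)$, by Peetre's inequality and the decay of
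$\psi$. Also $T:\H^1_n\to\H^{-1}_n$ and $(x\cdot\nabla)^kV_\al:\H^1_{n-1_\al}\to\H^0_n$
are bounded.
\item[(C2)] A chain is bounded from $\H^1_n$ to $\H^{-1}_{n'}$ provided that each $\al$
with $n_\al\neq n'_\al$ satisfies $\al\leq a$ for some label $a$. Indeed
$\H^j_n(X_a)$ does not depend on such an exponent, which can thus be changed when the
chain passes through $X_a$.
\item[(C3)] The commutator of a chain with an $\eta$-slow $\chi$ obeys the same bounds
with an extra factor $c\eta$. Indeed $\chi$ commutes with the potentials, the form
$[\chi,T]$ involves only $\nabla\chi$, and $[\chi,J_a[\psi]]$ maps $w$ to
$(\chi(x)-\chi(x_a))\psi\otimes w$, where $|\chi(x)-\chi(x_a)|\leq c\eta|x^a|$.
\end{itemize}

Let $\K_0$ be the dense subspace of $\K$ whose elements have all components in $\H^1$.
For an operator $Z$ we regard $\widetilde Z:=J^*ZJ$ as a matrix of forms on $\K_0$. We
also set
\begin{equation*}
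\Lambda u:=\Big(u-\sum_a\Pi_au,\ (J_a^*u)_a\Big)\ ,\quad
I_a:=\sum_{\{B,B'\}}\frac{Q_{BB'}}{|y_{BB'}|}\ ,\quad M_a:=\sum_{\{B,B'\}}M_{BB'}\ ,
\end{equation*}
where the last two sums run over the pairs of fragments of $a$. Note that $J\Lambda=1$.

\begin{Lemma}\label{lem1}
Let $Z$ be one of $H-\tau$, $S$ and $[iS,A]$, and let $\chi$ be $\eta$-slow.
\begin{itemize}
\item[{\rm (i)}] The form $\widetilde Z$ is bounded on $\K$, apart from the diagonal
terms $\jp{w_a,I_aw_a}$ that occur for $Z=H-\tau$. Also $\|\Lambda JU\|_t\leq c\|U\|_t$.
\item[{\rm (ii)}] With respect to $\|\cdot\|_t$, the forms $[\chi,\widetilde Z]$ and
$t[\chi,J^*J]$ and the operator $[\chi,\Lambda J]$ have norm at most $c\eta$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Each $\Theta_a$ is a sum of chains and is bounded in $\H^1$, so the group generated
by $A$ leaves $\H^1$ invariant. Commutation with $D$ turns a chain on $X$ into a sum of
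chains with the same labels. Hence $H\in C^2(A;\H^1,\H^{-1})$, and all entries of
$\widetilde Z$ are finite sums of chains.

The $(v,v)$ entry is covered by (C1) and (C3). In any other entry, consider a chain with
two distinct labels. If the channel $b$ is the row or the column index, the chain has a
label $a\neq b$. There is then a pair $\al$ with $\al\leq a$ and $\al\not\leq b$, and
$\dot\H^1(X_b)\subset\H^1_{-1_\al}(X_b)$ by \eqref{hardy}. So (C2) and (C3) give the
required bounds for this chain.

(b) In the row and column of a channel $a$ it remains to treat the operator $Z^\natural$
obtained from $Z$ on replacing $A$ by $D-\Theta_a$. For $\al\not\leq a$ write
$y:=y_\al(x_a)$, $y':=y_\al(x^a)$ and $r_\al(x):=V_\al(y+y')-q_\al/|y|$. We claim that
\begin{equation}\label{pure}
Z^\natural J_aw=J_az_aw+\sum_{\al\not\leq a}k_\al(x)\,w(x_a)\ ,\qquad
\|\jp{x^a}k_\al(\cdot,x_a)\|_{L^2(X^a)}\leq\frac c{|y|\jp y}\ ,
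\end{equation}
where $z_a$ equals $T_a+I_a$, $T_a$ and $2T_a$ for $Z=H-\tau$, $S$ and $[iS,A]$
respectively.

For $Z=H-\tau$ the identity holds with $k_\al=(r_\al\varphi_{a,l})_l$. By \eqref{inter},
commutation with $D-\Theta_a$ replaces $z_a$ by $[iz_a,D_a]$ and $k_\al$ by
$-(x\cdot\nabla+\frac12\dim X^a)k_\al+i\Theta_ak_\al$. This gives the stated $z_a$. It
also shows that $k_\al$ is a finite sum of terms $P\big(\psi\,(x\cdot\nabla)^kr_\al\big)$,
where $\psi\in\D^a$, and $P$ is either the identity or a finite rank operator in
$L^2(X^a)$ built from vectors of $\D^a$. By homogeneity the Coulomb part of
$(x\cdot\nabla)^kr_\al$ is $(-1)^kq_\al(|y+y'|^{-1}-|y|^{-1})$, which is bounded by
$c|y'||y|^{-1}|y+y'|^{-1}$. The map $x^a\mapsto y'$ is either zero or onto $\R^3$. In the
latter case Hardy's inequality in $X^a$ gives
$\||y+y'|^{-1}\jp{x^a}^j\psi\|\leq c\jp y^{-1}$. Together with \eqref{short} this proves
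\eqref{pure}.

By \eqref{hardy}, the map $w\mapsto k_\al w$ is bounded from $\dot\H^1$ to $L^2$, and
its commutator with $\chi$ is $O(\eta)$. The same holds for
$J_az_a:\dot\H^1\to\H^{-1}$, since $[\chi,J_az_a]=[\chi,J_a]z_a+J_a[\chi,z_a]$. Finally
$J_a^*Z^\natural J_a-z_a$ is the multiplication by a matrix bounded by
$c\sum_{\al\not\leq a}|y_\al|^{-2}$. It commutes with $\chi$ and is a bounded form on
$\dot\H^1$. The assertions on $\widetilde Z$ follow.

(c) The entries of $\Lambda J$ that act on $v$ are $1-\sum\Pi_a$ and $J_a^*$. Those that
act on $w_b$ are the identity, $J_a^*J_b$ with $a\neq b$, and $-\sum_{a\neq b}\Pi_aJ_b$.
The last two consist of chains with two labels. No factor $T$ or $V_\al$ occurs, so the
argument of (a) gives bounds with values in $\H^1$. The $L^2$ bounds for $\Lambda J$,
$[\chi,\Lambda J]$ and $[\chi,J^*J]$ follow from (C1) and (C3) with $j=0$.
\end{proof}

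In particular $\|u\|_t\leq\|\Lambda u\|_t\leq c\|u\|_t$, and \eqref{bounds} holds. This
proves the first sentence of Proposition \ref{prop}.

We now compare $H$ with $H_d:=H^d+T_d$. Let
$S_d:=\big[iH_d,D-\sum_{a\in\C,\,a\leq d}\Theta_a\big]-(H_d-\tau)$.

\begin{Lemma}\label{lem2}
Let $d\neq\amax$ and $1\leq R\leq R'$. Let $u=JU$, where the components of $U\in\K_0$
are supported in
$\{|y_\al|\leq R\hbox{ for }\al\leq d,\ |y_\al|\geq R'\hbox{ for }\al\not\leq d\}$.
\begin{itemize}
\item[{\rm (i)}] If $d\notin\C$, then
\begin{equation*}
|\jp{u,(S-S_d)u}|\leq c\frac{R^2}{R'}\|U\|_0^2\ ,\qquad
\|\jp{x^d}(H-H_d)u\|\leq c\frac{R^2}{R'}\|U\|_0\ .
\end{equation*}
\item[{\rm (ii)}] If $d\in\C$, then
\begin{gather*}
|\jp{u,(S-S_d)u}-\jp{w_d,M_dw_d}|\leq c\,(R')^{-\rho}\|U\|_0^2\ ,\\
\|(1-\Pi_d)(H-H_d)u\|\leq c\,(R')^{-1}\|U\|_0\ .
\end{gather*}
\end{itemize}
\end{Lemma}

\begin{proof}
The support condition forces $w_a=0$ unless $a\leq d$.

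(i) If $a<d$, some pair $\al\leq d$ is not contained in $a$, and \eqref{hardy} gives
$\|w_a\|\leq cR\|\nabla w_a\|$. So all components of $U$ have $\H^1$-norm at most
$cR\|U\|_0$. Every chain of $S-S_d$ or $H-H_d$ contains, for some $\al\not\leq d$, either
a factor $(x\cdot\nabla)^kV_\al$ or a label $b$ with $\al\leq b$. By (C1) and (C2) it
absorbs a weight $\jp{y_\al}$, which yields the factor $1/R'$. In the second estimate the
weight $\jp{x^d}\leq c(1+\sum_{\al\leq d}|y_\al|)$ costs one more factor $R$, by (C1).

(ii) Only $v$ and $w_d$ are non-zero. Let $S^\natural$ be defined with $D-\Theta_d$.
Every chain of $S-S^\natural$ has a label other than $d$. It thus absorbs any power of
some $\jp{y_\al}$ with $\al\not\leq d$, and contributes at most $c\|U\|_0^2/R'$. The
chains of $S^\natural-S_d$ contain a potential with $\al\not\leq d$, which gives the same
bound for the $(v,v)$ entry. Since $S_dJ_d=J_dT_d$, the off-diagonal entries obey this
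bound by \eqref{pure}. The second estimate also follows from \eqref{pure}.

There remains the $(w_d,w_d)$ entry. Let $m(x_d):=\sum_{\al\not\leq d}J_d^*r_\al J_d$.
Then $J_d^*(H-\tau)J_d=T_d+I_d+m$, and \eqref{inter} gives
\begin{equation*}
J_d^*(S^\natural-S_d)J_d=-m-x_d\cdot\nabla m\ .
\end{equation*}
Let $p$ be a finite sum of products of two elements of $\D^d$, and let $y,y'$ be as
in the previous proof. Use Taylor's formula where $|y'|\leq|y|/2$, and the decay of $p$ with
Hardy's inequality elsewhere. For $k\in\{0,1\}$ and $|y|\geq1$ this yields
\begin{equation*}
\int p\,(x\cdot\nabla)^kr_\al\,\de x^d=
(-1)^{k+1}q_\al\frac y{|y|^3}\cdot\int y'p\,\de x^d+O(|y|^{-2-\rho})\ .
\end{equation*}
Moreover $x_d\cdot\nabla\int pr_\al=\int p\,x\cdot\nabla r_\al+\int r_\al\,{\rm div}(x^dp)$
and $\int y'\,{\rm div}(x^dp)=-\int y'p$. Hence $m=M_d$ and $x_d\cdot\nabla m=-2M_d$, up
to $O(\sum_{\al\not\leq d}|y_\al|^{-2-\rho})$. We conclude by \eqref{hardy}.
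\end{proof}

The next lemma explains why charged pairs of fragments are absent from \eqref{sub}. The
potential $I_a$ may vanish on a cone, but it is small only on a set too thin to carry a
function of bounded kinetic energy.

\begin{Lemma}\label{lem3}
Let $B,B'$ be fragments of $a\in\C$ with $Q_{BB'}\neq0$, and let $r:=|y_{BB'}|$. For each
$\e>0$ there exists $R'$ such that
\begin{equation*}
\|r^{-1}w\|^2\ \leq\ \e\big(\|w\|_t^2+\|(T_a+t)^{-1/2}I_aw\|^2\big)
\end{equation*}
for all $t>0$ and all $w\in\H^1(X_a)$ supported in
$\{|y_\al|\geq R'\hbox{ for all }\al\not\leq a\}$.
\end{Lemma}

\begin{proof}
(a) For $\sigma,\sigma'\in(0,1)$ let $E_1$ be the set where $|y_\al|\leq\sigma r$ for
some $\al\not\leq a$, and let $E_2:=\{r|I_a|\leq\sigma'\}\setminus E_1$. By
\eqref{hardy}, $\int_{E_1}r^{-2}|w|^2\leq c\sigma^2\|\nabla w\|^2$. Fix $\sigma$ with
$c\sigma^2\leq\e/3$.

(b) Foliate $X_a$ by translating $B$ relative to all other fragments. Each leaf is
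parametrized by $y=y_{BB'}\in\R^3$, and on it
\begin{equation}\label{leaf}
I_a=\frac{Q_{BB'}}{|y|}+\sum_{B''\neq B,B'}\frac{Q_{BB''}}{|y-p_{B''}|}+\beta
\end{equation}
with constants $p_{B''}=y_{B''B'}$ and $\beta\in\R$. If the shell
$\Sigma=\{\ell\leq|y|\leq2\ell\}$ meets $E_2$, then $|p_{B''}|\geq\sigma\ell$ for all $B''$.

We claim that $|E_2\cap\Sigma|\leq\omega(\sigma')|\Sigma|$, where $\omega(\sigma')\to0$ as
$\sigma'\to0$, uniformly in the leaf and in $\ell$. By scaling we may take $\ell=1$. If the
claim failed along a sequence $\sigma'\to0$, we could assume that each $p_{B''}$
converges in $\{|p|\geq\sigma\}\cup\{\infty\}$ and that $\beta$ converges in
$[-\infty,\infty]$. The functions \eqref{leaf} then converge almost everywhere. The limit
is either infinite, or real analytic outside a finite set and unbounded at $y=0$. In both
cases it is non-zero almost everywhere, and dominated convergence gives a contradiction.

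The H\"older and Sobolev inequalities on $\Sigma$ now give
\begin{equation*}
\int_{E_2\cap\Sigma}r^{-2}|w|^2\,\de y\ \leq\
c\,\omega(\sigma')^{2/3}\int_\Sigma\big(|\nabla_yw|^2+r^{-2}|w|^2\big)\,\de y\ .
\end{equation*}
Sum over dyadic shells, integrate over the leaves and use \eqref{hardy}. For $\sigma'$
small we obtain $\int_{E_2}r^{-2}|w|^2\leq\frac\e3\|\nabla w\|^2$.

(c) Let $\theta\geq0$ be smooth, with $\theta=0$ on $[0,\frac12]$ and $\theta=1$ on
$[1,\infty)$. Set $h:=I_a\prod_{\al\not\leq a}\theta\big(|y_\al|/(\sigma r)\big)$. Then
$|h|\leq c_\sigma r^{-1}$ and $|\nabla h|\leq c_\sigma r^{-2}$, so that
$\|hw\|_t\leq c_\sigma\|w\|_t/R'$. Since $hI_a\geq0$, we get
\begin{equation*}
\sigma'^2\int_{X_a\setminus(E_1\cup E_2)}r^{-2}|w|^2\ \leq\ \jp{hw,I_aw}\ \leq\
\frac{c_\sigma}{R'}\,\|w\|_t\,\|(T_a+t)^{-1/2}I_aw\|\ .
\end{equation*}
It suffices to take $R'$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
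(a) For each $d$ define $A^d$, $S^d$ and the norms on $X^d$ by means of the channels
$a<d$. We prove by induction on $d$ that \eqref{M} holds for $H^d$, with the restriction
$u\perp\ker(H^d-\tau)$ when $d\in\C$.

Condition \eqref{sub} is inherited by $H^d$. To see this, test it on the product of a
compactly supported function on $X_a\cap X^d$ and of a normalized function on $X_d$
compactly supported off the collision planes, and dilate the second factor to infinity.

To lighten the notation we call $H$ the operator reached at the current step, and $\amax$
its decomposition. Its set of channels may be empty. The letter $d$ is now used for its
proper subsystems, for which the claim is known with common constants. Put
$E:=H+s-\tau-\kappa$. We first show that there are $\delta$, $C$ and $L$ such that
\begin{equation}\label{Mc}
\jp{u,(S+t)u}+C\|Eu\|_{t,*}^2+C\|\Lambda u\|^2_{L^2(|x|\leq L)}\ \geq\ \delta\|u\|_t^2
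\end{equation}
for all $u\in\H^1$, all small $\kappa>0$ and all $s\geq0$. At the first step $X=\{0\}$
and this is trivial.

(b) We construct a partition of unity that depends on a small $\eta$ and a large
$K\geq2$. Let the index $k$ take one more value than there are pairs. Choose disjoint
intervals $(\ell_k,L_k)$ and numbers $R_k$ with $1\leq\ell_k<R_k<KR_k^2<L_k$. Choose smooth
functions $\theta_k^\pm$ with values in $[0,1]$ such that
\begin{gather*}
\theta_k^-=1\hbox{ on }[0,\ell_k]\ ,\qquad\theta_k^-=0\hbox{ on }[R_k,\infty)\ ,\\
\theta_k^+=0\hbox{ on }[0,KR_k^2]\ ,\qquad\theta_k^+=1\hbox{ on }[L_k,\infty)\ .
\end{gather*}
If the ratios $R_k/\ell_k$ and $L_k/(KR_k^2)$ are large, one can achieve
$|(\theta_k^\pm)'(r)|\leq\eta\jp r^{-1}$. For $d\leq\amax$ let
\begin{equation*}
g_{d,k}:=\prod_{\al\leq d}\theta_k^-(|y_\al|)\prod_{\al\not\leq d}\theta_k^+(|y_\al|)\ .
\end{equation*}
For each $x$, some interval $(\ell_k,L_k)$ contains no $|y_\al(x)|$. The relation
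$|x_i-x_j|\leq\ell_k$ is then transitive, so it defines a $d$ with $g_{d,k}(x)=1$. Hence
the functions $\chi_{d,k}:=g_{d,k}\big(\sum g_{d',k'}^2\big)^{-1/2}$ are $c\eta$-slow and
their squares add up to $1$. Their number does not depend on $\eta$ or $K$.

Let $U:=\Lambda u$, and let $u_\chi:=J\chi U$ for $\chi=\chi_{d,k}$. Lemma \ref{lem1} and
the inequality $|s-\kappa|\leq t$ give
\begin{gather}
\label{ims}\sum_\chi\jp{u_\chi,(S+t)u_\chi}\leq\jp{u,(S+t)u}+c\eta\|u\|_t^2\ ,\\
\label{loc}\|Eu_\chi\|_{t,*}\leq c\|Eu\|_{t,*}+c\eta\|u\|_t\ ,\qquad
\|\Lambda u_\chi-\chi U\|_t\leq c\eta\|u\|_t\ .
\end{gather}
The last bound uses $\Lambda JU=U$. Since $U=\sum\chi^2U$, it implies that
\begin{equation}\label{low}
\|u\|_t^2\leq c\sum_\chi\|u_\chi\|_t^2
\end{equation}
for small $\eta$. Let $\RR$ denote any quantity bounded by
$(c\eta+o(1))(\|u\|_t^2+\|Eu\|_{t,*}^2)$, where $o(1)\to0$ as $K\to\infty$. We claim that
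for $d\neq\amax$
\begin{equation}\label{piece}
\jp{u_\chi,(S+t)u_\chi}+c\|Eu\|_{t,*}^2\ \geq\ \delta_1\|u_\chi\|_t^2-\RR\ ,
\end{equation}
with $\delta_1>0$ independent of $\eta$ and $K$. Lemma \ref{lem2} applies to $\chi U$
with $R=R_k$ and $R'=KR_k^2$.

(c) Let $d\notin\C$, so that $S_d=S^d+T_d$. Take the Fourier transform in $x_d$, with
dual variable $\xi$. Apply the induction hypothesis to $\hat u_\chi(\cdot,\xi)$, with
$s+|\xi|^2$ in place of $s$, and integrate over $\xi$. The integrated dual norm
$\|\cdot\|_{d,*}$ is given by \eqref{dual} with the sum restricted to $a<d$. Therefore
$\|f\|_{d,*}\leq\|f\|_{t,*}$, and by duality the integrated norm of $u_\chi$ is at least
$\|u_\chi\|_t$. Thus
\begin{equation*}
\jp{u_\chi,(S_d+t)u_\chi}+c_1\|(H_d+s-\tau-\kappa)u_\chi\|_{d,*}^2\geq\delta\|u_\chi\|_t^2\ .
\end{equation*}
Hardy's inequality in $X_a\cap X^d$ also gives $\|f\|_{d,*}\leq c\|\jp{x^d}f\|$. So
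\begin{equation*}
\|(H_d+s-\tau-\kappa)u_\chi\|_{d,*}\leq\|Eu_\chi\|_{t,*}+c\|\jp{x^d}(H-H_d)u_\chi\|\ ,
\end{equation*}
and \eqref{piece} follows from \eqref{loc} and Lemma \ref{lem2}(i).

(d) Let $d\in\C$, and let $w$ be the $d$-component of $\chi U$. Write
$u_\chi=J_dw'+u^\perp$ with $\Pi_du^\perp=0$. By \eqref{loc},
$\|w'-w\|_t\leq c\eta\|u\|_t$. By \eqref{inter}, $S_d$ commutes with $\Pi_d$. It equals
$T_d$ on the range of $\Pi_d$, and as a form it equals $S^d+T_d$ on the kernel. Lemma
\ref{lem2}(ii) therefore gives
\begin{equation*}
\jp{u_\chi,(S+t)u_\chi}=\|w\|_t^2+\jp{w,M_dw}+\jp{u^\perp,(S^d+T_d+t)u^\perp}+\RR\ .
\end{equation*}
The last bracket is treated as in (c), since
\begin{equation*}
(H_d+s-\tau-\kappa)u^\perp=(1-\Pi_d)Eu_\chi-(1-\Pi_d)(H-H_d)u_\chi\ .
\end{equation*}
It is at least $\delta\|u^\perp\|_t^2-c\|Eu\|_{t,*}^2-\RR$.

For the first two terms we use the $d$-th row of $J^*EJ$. By Lemma \ref{lem1}(i) and
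\eqref{loc},
\begin{equation*}
\|(T_d+t)^{-1/2}I_dw\|\leq\|Eu_\chi\|_{t,*}+c\|u\|_t\leq c\big(\|Eu\|_{t,*}+\|u\|_t\big)\ .
\end{equation*}
Lemma \ref{lem3} then shows that the terms of $\jp{w,M_dw}$ with $Q_{BB'}\neq0$ are of
type $\RR$. By \eqref{sub}, $\|w\|_t^2+\jp{w,M_dw}\geq\delta_0\|w\|_t^2-\RR$. As
$\|u_\chi\|_t\leq\|w'\|_t+\|u^\perp\|_t$, we obtain \eqref{piece} again.

(e) For $d=\amax$ the function $\chi$ has compact support. Since $S-T$ is bounded from
$\H^1$ to $L^2$, we have
$\jp{u_\chi,(S+t)u_\chi}\geq\frac12\|u_\chi\|_t^2-c\|\chi U\|_{L^2}^2$. Add this to the
inequalities \eqref{piece} and use \eqref{ims} and \eqref{low}. For $\eta$ small and $K$
large, the terms $\RR$ can be absorbed. This proves \eqref{Mc}.

(f) It remains to remove the local term from \eqref{Mc}. If \eqref{M} failed, there
would be $\kappa_n\to0$, $s_n\geq0$ and admissible $u_n\in\H^1$ such that, with obvious
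notation,
\begin{equation*}
\|u_n\|_{t_n}=1\ ,\qquad\|E_nu_n\|_{t_n,*}\to0\ ,\qquad\limsup\,\jp{u_n,(S+t_n)u_n}\leq0\ .
\end{equation*}
We may assume that $s_n\to s\in[0,\infty]$ and that $u_n\to u$ weakly in $\S$. If
$s=\infty$, the local term is $O(1/t_n)$, which contradicts \eqref{Mc}. If $s<\infty$,
then $(H+s-\tau)u=0$ in the sense of distributions.

Suppose that $s=0$. Then $u=0$. If the current system lies strictly above a channel, this
is the absence of $\tau$-states. If it is itself a channel, it follows from the
orthogonality condition. Otherwise $u\in\H^1$ and $\tau$ is not an eigenvalue. By
Rellich's theorem the local term tends to $0$, which contradicts \eqref{Mc}.

Suppose that $0<s<\infty$. The norms $\|\cdot\|_{t_n}$ are then uniformly equivalent to
that of $\H^1$. So $u\in\H^1$ and $Hu=(\tau-s)u$. The virial theorem
\cite[Prop.~7.2.10]{ABG} gives $\jp{u,[iH,A]u}=0$, that is $\jp{u,(S+s)u}=2s\|u\|^2$. Also
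$E_n(u_n-u)\to0$ in $\H^{-1}$. Applying \eqref{Mc} to $u_n-u$, which tends weakly to
$0$, we get
\begin{equation*}
\jp{u_n,(S+t_n)u_n}\ \geq\ 2s\|u\|^2+\delta\|u_n-u\|_{t_n}^2+o(1)\ .
\end{equation*}
Hence $u=0$ and $\|u_n\|_{t_n}\to0$. This contradiction completes the induction.
\end{proof}

\section{Proofs of the theorems}\label{secproof}

\begin{proof}[Proof of Theorem \ref{thmabs}]
We follow Mourre's scheme \cite{M} in the form used in \cite{BM} and \cite{R}, with an
additional factor $e^{i\e}$. It suffices to treat $z=\lambda+i\mu$.

(a) Let $k:=\lambda-\tau$, $t:=k+2\mu$ and $\zeta_\e:=(k+i\mu)e^{i\e}$, and consider
\begin{equation*}
L_\e:=H-\tau-i\e S-\zeta_\e\ :\ \G^1\to\G^{-1}\ .
\end{equation*}
Inequality \eqref{M} with $\kappa=k+\mu$ and $s=\mu$ reads
\begin{equation*}
\delta\|u\|_t^2\leq\jp{u,(S+k)u}+2\mu\|u\|^2+c_1\|(H-\lambda)u\|_{t,*}^2\ .
\end{equation*}
Since $\im\zeta_\e=k\sin\e+\mu\cos\e$, we have for $0<\e\leq1$
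\begin{equation*}
\jp{u,(S+k)u}\leq-\tfrac1\e\im\jp{u,L_\e u}-\tfrac\mu{2\e}\|u\|^2+c\e^2\|u\|_t^2\ .
\end{equation*}
Next, $H-\lambda=L_\e+i\e S+\zeta_\e-k$ with $|\zeta_\e-k|\leq\e k+\mu$, and
$\|u\|_{t,*}^2\leq c_0\|u\|^2/t$. Therefore
\begin{equation*}
\|(H-\lambda)u\|_{t,*}^2\leq c\big(\|L_\e u\|_{t,*}^2+\e^2\|u\|_t^2+\mu\|u\|^2\big)\ .
\end{equation*}
So there is $\e_0>0$, depending only on $c_0$, $c_1$ and $\delta$, such that for
$0<\e\leq\e_0$
\begin{equation}\label{quad}
\|u\|_t^2\leq c\big(\e^{-1}|\jp{u,L_\e u}|+\|L_\e u\|_{t,*}^2\big)\ .
\end{equation}
The same inequality holds for $L_\e^*$. Both operators are thus bounded below, and
$L_\e$ has a bounded inverse $G_\e$. Let $\|f\|_\E=1$ and $F_\e:=\jp{f,G_\e f}$. From
\eqref{quad} we get
\begin{equation}\label{quad2}
\|G_\e f\|_0^2+\|G_\e^*f\|_0^2\leq c\big(\e^{-1}|F_\e|+1\big)\ ,\qquad
|F_\e|\leq\|G_\e f\|_0\leq c/\e\ .
\end{equation}

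(b) One has $G_\e'=iG_\e(S+\zeta_\e)G_\e$. As $L_\e$ is of class $C^1(A;\G^1,\G^{-1})$,
its inverse is of class $C^1(A;\G^{-1},\G^1)$, and
\begin{equation*}
[G_\e,A]=iG_\e\big(H-\tau+S-i\e[iS,A]\big)G_\e\ .
\end{equation*}
Substituting $H-\tau=L_\e+i\e S+\zeta_\e$, we find
\begin{equation*}
G_\e'=[G_\e,A]-iG_\e+\e\,G_\e\big(S-[iS,A]\big)G_\e\ .
\end{equation*}
Now $\jp{f,[G_\e,A]f}=\jp{G_\e^*f,Af}-\jp{Af,G_\e f}$. By \eqref{bounds} and
\eqref{quad2} it follows that $|F_\e'|\leq c\,\e^{-1/2}(1+|F_\e|)$. Since
$|F_{\e_0}|\leq c$, Gronwall's lemma gives $|F_\e|\leq c$ on $(0,\e_0]$.

(c) For fixed $z$, $L_\e$ converges in norm to the isomorphism $H-z:\G^1\to\G^{-1}$ as
$\e\to0$. Hence $F_\e\to\jp{f,(H-z)^{-1}f}$, which proves the theorem. We also obtain,
uniformly in $z$,
\begin{equation}\label{rate}
|F_\e-\jp{f,(H-z)^{-1}f}|\leq c\,\e^{1/2}\ .
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcoul}]
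Take $\tau=0$, $A=D$ and $\|u\|_t^2=\|\nabla u\|^2+t\|u\|^2$. Then $S=T$ and
$[iS,A]=2T$. So \eqref{bounds} and \eqref{M} hold with $c_0=3$, $c_1=0$, $\delta=1$ and
$\kappa_0=\infty$. Let $n:=\dim X\geq3$ and $f:=|x|^{-1}g$ with $g\in L^2$. Hardy's
inequality gives $\|f\|_{0,*}\leq\frac2{n-2}\|g\|$. Since $iDf={\rm div}(xf)-\frac n2f$,
we also have $\|Df\|_{0,*}\leq(1+\frac n{n-2})\|g\|$. Thus $\|f\|_\E\leq6\|g\|$. The
result follows from Theorem \ref{thmabs} by polarization.
\end{proof}

For the remaining proofs we note that, by \eqref{hardy} and the decay of the
$\varphi_{a,l}$,
\begin{equation}\label{wt}
\|\jp x^{-1}u\|_{\H^1}+\|\jp x^{-1}x\cdot\nabla u\|\leq c\|u\|_0\qquad(u\in\S)\ .
\end{equation}
By (C1), $H$ and $S$ therefore act continuously from $\S$ to a weighted space
$\H^{-1}_n$. We need a Green formula on $\S$.

\begin{Lemma}\label{green}
Let $Z:=H-\tau-i\e S$ with $\e\geq0$. If $u,u'\in\S$ and if $f:=Zu$ and $f':=Z^*u'$
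belong to $\S^*$, then $\jp{u',f}=\jp{f',u}$.
\end{Lemma}

\begin{proof}
Write $u=JU$ and $u'=JU'$. Let $\chi$ be $\eta$-slow, compactly supported and equal to
$1$ for $|x|\leq1/\eta$. The functions $J\chi U$ and $J\chi U'$ belong to every
$\H^1_n$. By Lemma \ref{lem1}(ii), extended from $\K_0$ by continuity,
\begin{equation*}
\jp{J\chi U',f}-\jp{f',J\chi U}=\jp{U',[\chi,\widetilde Z]U}=O(\eta)\ .
\end{equation*}
As $\eta\to0$ we have $\chi U\to U$ and $\chi U'\to U'$ in $\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
(a) Assume (i). The $\Theta_a$ are bounded in $\jp xL^2$, so \eqref{wt} gives
$\|\jp x^{-1}u\|+\|\jp x^{-1}Au\|\leq c\|u\|_0$. By duality
$\|\jp x^{-1}g\|_\E\leq c\|g\|$. Proposition \ref{prop} and Theorem \ref{thmabs} now yield
(ii), after halving $\kappa_0$. Smoothness and absolute continuity follow from (ii) by
Kato's theory \cite[Sec.~XIII.7]{RS}.

(b) Still under (i), let $f:=\jp x^{-1}g$. By \eqref{rate} and polarization, the weak
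limits exist if $F_\e(z)$ converges as $z\to\tau$ for each fixed $\e$. Take two sequences
$z_n,z_n'\to\tau$ in the upper quadrant. By \eqref{quad2} we may assume that
$G_\e(z_n)f\to u$ and $G_\e(z_n')^*f\to u'$ weakly in $\S$. Then $Zu=f=Z^*u'$. By Lemma
\ref{green}, the limit $\jp{f,u}$ of $F_\e(z_n)$ equals the limit $\jp{u',f}$ of
$F_\e(z_n')$. So the bounded function $F_\e$ has a single limit point at $\tau$. The
lower quadrant is handled by taking adjoints.

(c) Assume (ii), and let $u\in\S$ solve $(H-\tau)u=0$. Let $u_L:=\theta(|x|/L)u$, where
$\theta\in C_c^\infty(\R)$ equals $1$ on $[0,1]$. The function $f_L:=(H-\tau)u_L$
involves only $u$ and its radial derivative, and
\begin{equation*}
\|\jp xf_L\|\leq c\,\big\|\jp x^{-1}(|u|+|x\cdot\nabla u|)\big\|_{L^2(|x|\geq L)}\ .
\end{equation*}
This tends to $0$ as $L\to\infty$ by \eqref{wt}. Apply (ii) to the identity
$u_L=(H-\tau-i\mu)^{-1}(f_L-i\mu u_L)$ and let $\mu\to0$. We get
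$\|\jp x^{-1}u_L\|\leq c\|\jp xf_L\|$, and hence $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgen}]
Let $H_g:=H+gW$. For $d\leq a$ one has $H_g^d=H^d$, so $a$ remains a subcritical channel.
For $d\not\leq a$ one has $H_g^d=H^d+gW^d$, where $W^d>0$ everywhere.

Let $d\not\leq a$, and let $u_g$ and $u_{g'}$ be eigenfunctions of $H_g^d$ and $H_{g'}^d$
with eigenvalue $\tau$. Then
\begin{equation}\label{orth}
(g-g')\jp{u_{g'},W^du_g}=0\ .
\end{equation}
The non-zero vectors $(W^d)^{1/2}u_g$ are thus mutually orthogonal in the separable space
$L^2(X^d)$, and only countably many $g$ can occur. We discard these values for all such
$d$. For the remaining $g$, the only channel of $H_g$ is $a$, and the spaces $\S^d$ do
not depend on $g$.

Now let $d>a$. By \eqref{hardy}, $(W^d)^{1/2}$ is bounded from $\S^d$ to $L^2(X^d)$. If
$u_g$ and $u_{g'}$ are $\tau$-states of $H_g^d$ and $H_{g'}^d$, then
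$(H_g^d-\tau)u_{g'}=(g-g')W^du_{g'}$ belongs to $(\S^d)^*$. Lemma \ref{green}, applied to
$H_g^d$ with $\e=0$, gives \eqref{orth} again. So $\tau$-states exist for at most
countably many $g$.
\end{proof}

\end{document}
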